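# The colored Jones polynomials of knots with long shadows and quantum modularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic $\mathrm{SL}(2;\mathbb Z)$ transformation law for the colored Jones polynomials of every knot that has a special shadow whose slopes are longer than an absolute constant. The law holds for a small complex deformation parameter $u$ and has an exponentially small error. For these knots it gives H. Murakami's quantum modularity conjecture when $\operatorname{Re}u>0$, and the asymptotic formula of Zagier's conjecture when $u=0$. Every knot enters this class after sufficiently many twists along a suitable unlink.

## 1. Introduction

Let $J_n(K;q)$ be the $n$-dimensional colored Jones polynomial of a knot $K\subset S^3$, normalized to be $1$ for the unknot. Put $\mathbf e(x):=e^{2\pi ix}$. For hyperbolic $K$, let $\operatorname{CV}(K)=\operatorname{Vol}(K)+i\operatorname{CS}(K)$ be the complex volume, defined modulo $i\pi^2$. Let $v(u)$ be the logarithmic holonomy of the longitude when that of the meridian is $u$.

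Fix $\eta=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\mathrm{SL}(2;\mathbb Z)$ with $c>0$, and a positive integer $p$. For a large integer $N$ and a small complex number $u$, put
$$X:=\frac{2N\pi i}{u+2p\pi i},\quad L:=cX+d,\quad \hbar:=\frac{2c\pi i}{L},\quad U:=\frac{cX}{L}\,u,$$
$$n:=cN+dp,\qquad q:=\mathbf e(\eta(X)),\qquad \tilde q:=\mathbf e(X).$$

**Conjecture 1.1** (Zagier [Z]). *If $K$ is hyperbolic and $u=0$, then for a constant $C_{K,\eta}$,*
$$\frac{J_n(K;q)}{J_p(K;\tilde q)}\underset{N\to\infty}{\sim}C_{K,\eta}\left(\frac{2\pi}{\hbar}\right)^{3/2}e^{i\operatorname{CV}(K)/\hbar}.$$

**Conjecture 1.2** (H. Murakami [M2]). *If $K$ is hyperbolic and $u\notin\pi i\mathbb Q$ is small, then*
$$\frac{J_n(K;q)}{J_p(K;\tilde q)}\underset{N\to\infty}{\sim}C_{K,\eta}(u)\frac{\sqrt{-\pi}}{2\sinh(u/2)}\left(\frac{T_K(u)}{\hbar}\right)^{1/2}e^{S_K(u)/\hbar}.$$
*Here $T_K$ is the adjoint Reidemeister torsion, $S_K$ is the Chern–Simons potential, and $C_{K,\eta}(u)$ is independent of $p$.*

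For $p=1$ and $\eta(X)=-1/X$, these are refinements of the volume conjecture and of its parametrized version [M1].

Conjecture 1.1 is known for the figure-eight knot [GZ], and for the hyperbolic knots with at most seven crossings other than $7_2$ [BD]. The latter work builds on Ohtsuki's method [O]. Conjecture 1.2 was proved in [M2] for the figure-eight knot, $\eta(X)=-1/X$, and real $u$ with $0<u<\operatorname{arccosh}(3/2)$. The volume conjecture itself has been treated for twist knots [CZ] and double twist knots [JM]. We know of no published proof of either modularity conjecture for infinitely many hyperbolic knots.

A *shadow* of $K$ is a collapsible, locally flat, simple spine $Y$ of the four-ball with $\partial Y=K$ [CM]. We call it *special* if it has a vertex, its edges are intervals, the region $R_0$ meeting $K$ is an annulus, and the other regions, called *closed*, are disks. A region $R$ has a gleam $g_R\in\frac12\mathbb Z$, and its boundary passes through vertices $k_R$ times. Its *slope length* [CT, IK] is
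$$\ell_R:=\sqrt{k_R^2+4g_R^2}.$$

**Theorem 1.3.** *There is an absolute constant $\ell_0$ with the following property. Let $K$ have a special shadow with $\ell_R\ge\ell_0$ for every closed region $R$. Then $K$ is hyperbolic. For each $\eta$ there is a holomorphic function $I_\eta(U,X)$, independent of $p$, with an asymptotic expansion*
$$I_\eta(U,X)\sim L^{1/2}e^{S_K(U)/\hbar}\sum_{k\ge0}a_k(U)\hbar^k,\tag{1.1}$$
*where the $a_k$ and $S_K$ are holomorphic near $0$, and*
$$S_K(0)\equiv i\operatorname{CV}(K)\pmod{\pi^2},\qquad 2S_K'(u)=v(u)+2\pi i.$$
*For each $p$ there are $u_1,\delta_0>0$ such that, uniformly for $|u|\le u_1$,*
$$J_n(K;q)=J_p(K;\tilde q)\,\frac{1-e^{-uX}}{1-e^{-U/c}}\,I_\eta(U,X)+O\!\left(e^{N\left(\frac{\operatorname{Vol}(K)}{2p\pi}-\delta_0\right)}\right).\tag{1.2}$$
*If $c=1$, then $a_0(0)\ne0$.*

The fraction in (1.2) equals $L$ at $u=0$ and is bounded when $\operatorname{Re}u>0$. This accounts for the weights $3/2$ and $1/2$ in the two conjectures.

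**Corollary 1.4.** *For a knot as in Theorem 1.3, Conjecture 1.1 holds to all orders in $\hbar$ whenever $J_p(K;\tilde q)\neq0$. Conjecture 1.2 holds for small $u$ with $\operatorname{Re}u>0$.*

**Corollary 1.5.** *Every knot $K_0$ has an unlink in its complement with the following property. Every knot obtained from $K_0$ by sufficiently many full twists, of either sign, along each component of the unlink satisfies Theorem 1.3.*

**Remark 1.6.** We do not prove the conjectures for all hyperbolic knots, and the result has three further limits.

- As in [BD, Conjecture 1], the conjectures are read as asymptotic expansions. For $c>1$ we do not exclude that the leading constant vanishes.
- The radius $u_1$ depends on $K$, $\eta$ and $p$.
- We do not identify $a_0$ with the torsion. Conjecture 1.2 does not require this, since $C_{K,\eta}(u)$ is unspecified.

The closest earlier results concern closed manifolds. Shen [S] and Meng, Wu, T. Yang and Y. Yang [MWYY] prove the Chen–Yang conjecture for fillings of fundamental shadow link complements that are long or that lose little volume. A reflection symmetry of $6j$-symbols is a key ingredient of [MWYY], and it is essential here as well. Cancellation of a leading Fourier coefficient also appears in [CZ]. We take the factorization of $q$-factorials from [BD, M2], and the use of octahedral geometry from [C, V, BDKY, WY]. Three points require new arguments: a sharp bound on $6j$-symbols for all colors near an arbitrary root of unity, the reflection symmetry for arbitrary $\eta$, and a threshold that is independent of the shadow.

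Section 2 factors $q$-hypergeometric terms, and Section 3 applies this to the shadow formula. Section 4 approximates the $6j$-symbols. Section 5 locates the saddle point, and Section 6 replaces the sum by an integral. The theorem is proved in Section 7 and the corollaries in Section 8. Proofs of the lemmas are collected in Section 9.

## 2. Preliminaries

Put $h:=1/L$ and $\kappa:=L/(c\pi)=2i/\hbar$, so that $\eta(X)=(a-h)/c$. Let $\Lambda$ be the Lobachevsky function, and put $v_8:=8\Lambda(\pi/4)$.

We use Faddeev's quantum dilogarithm [F] in the form
$$\Psi(s):=\exp\left(\frac14\int\frac{e^{(1+h-2s)x}}{x\sinh x\,\sinh hx}\,dx\right),$$
where the contour is the real line, indented above $0$. It is meromorphic, with poles at $-\mathbb Z_{\ge0}h-\mathbb Z_{\ge0}$ and zeros at $\mathbb Z_{>0}h+\mathbb Z_{>0}$. It satisfies
$$\Psi(s+h)=(1-\mathbf e(-s))\Psi(s),\qquad\Psi(s+1)=(1-\mathbf e(-s/h))\Psi(s).\tag{2.1}$$
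As $h\to0$ in a small sector, $\log\Psi(s)-\operatorname{Li}_2(\mathbf e(-s))/(2\pi ih)$ has an asymptotic power series in $h$, locally uniformly for $0<\operatorname{Re}s<1$. The inversion formula gives $\Psi(h)=h^{1/2}\exp\bigl(\pi^2/(12\pi ih)+c_0+c_1h\bigr)$ with constants $c_0,c_1$.

Let $\langle m\rangle\in\{0,\dots,c-1\}$ be the residue of $m$ modulo $c$. For $\nu\in\mathbb Z/c$ define
$$G(\nu,\xi):=\prod_{r=0}^{c-1}\Psi\left(\frac{\xi+(c-r)h+\langle a(r-\nu)\rangle}{c}\right),\qquad\varphi(\nu,\xi):=\frac{G(\nu,\xi)}{G(0,0)}.$$
The distribution relation for $\operatorname{Li}_2$ gives, for $0<\operatorname{Re}\xi<1$,
$$\varphi(\nu,\xi)\sim L^{1/2}\exp\left(\frac{\operatorname{Li}_2(\mathbf e(-\xi))-\pi^2/6}{\hbar}\right)\bigl(\varphi_0(\nu,\xi)+\varphi_1(\nu,\xi)\hbar+\cdots\bigr),\tag{2.2}$$
where $\varphi_0$ has no zeros.

Put $\gamma(k):=(-1)^kq^{k(k+1)/2}$ and $(q)_k:=\prod_{j=1}^k(1-q^j)$. Extend the latter to negative indices by $(q)_{-k-1}:=\gamma(k)/(q)_k$ for $k\ge0$; this omits the vanishing factor.

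**Lemma 2.1.** *Let $X$ be real and irrational. For integers $k,\tilde k$, put $\nu=k-d\tilde k$ and $\xi=hk-\tilde k$. Then*
$$\frac{(q)_k}{(\tilde q)_{\tilde k}}=\begin{cases}\varphi(\nu,\xi)&(k,\tilde k\ge0),\\ h\,\varphi(\nu,\xi)&(k,\tilde k<0),\end{cases}\qquad\frac{\gamma(k;q)}{\gamma(\tilde k;\tilde q)}=\chi(\nu)\,\mathbf e\!\left(-\frac{\xi(\xi+h-1)}{2ch}\right).$$
*Here $\chi(\nu)$ is a root of unity that depends only on $\nu$ modulo $c$.*

Fix a large $M$, depending on $K$ and $p$. Call $X$ *tame* if it is real and irrational and $\operatorname{dist}(mX,\mathbb Z)\ge1/N$ for $1\le m\le M$. We write $x\preceq y$ if $|x|\le N^C|y|$, where $C$ depends only on $K,\eta,p$. For tame $X$ and $|hk|\le M-1$ we have
$$\log|(q)_k|=-\kappa\Lambda(\pi hk)+O(\log N).\tag{2.3}$$
Indeed, on each residue class modulo $c$, the sum of $\log|1-q^j|$ is a Riemann sum of step $h$. Tameness keeps every factor at least of order $N^{-2}$.

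A *term* on a lattice $\mathcal L$ is an expression
$$Z(k)=\epsilon(k)\,q^{\Omega(k)}\prod_m(q)_{l_m(k)}^{\pm1}.$$
Here the $l_m$ are integral affine forms, $\epsilon$ is a constant times a character with values in the fourth roots of unity, and $\Omega=\Omega_2+\Omega_1+\Omega_0$ is a rational quadratic polynomial, split by degree. We call $\epsilon q^\Omega$ the *monomial* of $Z$.

The term is *proper* if $\Omega$ is integer valued and $\epsilon=\pm(-1)^{2\Omega_2}$. Equivalently, its monomial is, up to sign, a product of factors $\gamma(l)^{\pm1}$ with $l$ integral affine.

Applying Lemma 2.1 to each factor of a proper term gives
$$Z(k;q)=Z(\tilde k;\tilde q)\,\Phi_Z(k-d\tilde k,\;hk-\tilde k),\tag{2.4}$$
provided that every $l_m$ is nonnegative at $k$ and $\tilde k$. A factorial that is negative at both points contributes an extra $h^{\pm1}$. The *symbol* $\Phi_Z(\nu,\xi)$ is meromorphic in $\xi\in\mathcal L\otimes\mathbb C$, and depends on $\nu$ only modulo $c\mathcal L$.

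For any term, proper or not, define its *exponent* to be
$$4\pi^2(\Omega_2-\Omega_1+\Omega_0)(\xi)+\sum_m\pm\left(\operatorname{Li}_2(\mathbf e(-l_m^*(\xi)))-\frac{\pi^2}6\right),$$
where $l^*$ is $l$ with the sign of its constant term reversed. Suppose that $Z$ is proper and $0<\operatorname{Re}l_m^*<1$. By (2.2), $\Phi_Z$ is then a power of $L^{1/2}$, times $\exp(\text{exponent}/\hbar)$, times an asymptotic series whose leading term has no zeros.

Put $\{k\}:=q^{k/2}-q^{-k/2}$ and $\{k\}!:=(-1)^kq^{-k(k+1)/4}(q)_k$. The exponent of $\{k\}!$ is $-2i\Lambda(\pi\xi)$. Also $\{k\}!\,\{-k-1\}!=\pm1$.

**Lemma 2.2.** *If a proper term satisfies $Z^4=1$ identically in $q$, away from finitely many hyperplanes, then $\Phi_Z$ is an integral power of $L$.*

## 3. Summation

Let $Y$ be a special shadow of $K$ with $V$ vertices. It has $2V$ edges and $V+1$ closed regions. Choose $g_{R_0}$ so that $K$ has framing zero.

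A coloring assigns an integer $j_R$ to each region. It is *admissible* if the three colors at each edge have even sum and satisfy the triangle inequalities. For such a triple $j,j',j''$ with half-sum $T$, put
$$D:=(-1)^T\frac{\{T-j\}!\{T-j'\}!\{T-j''\}!}{\{T+1\}!}.$$

Number the six sheets at a vertex so that its four edges carry the sheets $123$, $156$, $246$ and $345$. Let $T_1,\dots,T_4$ and $D_1,\dots,D_4$ belong to these edges. Let $Q_1,Q_2,Q_3$ be the half-sums of the colors on $2356$, $1245$ and $1346$. Put
$$r(j,z):=\frac{(-1)^z\{z+1\}!}{\prod_m\{z-T_m\}!\prod_k\{Q_k-z\}!}=-q^{\mu(j)/2}\,r^\natural(j,z),$$
where
$$r^\natural(j,z):=\gamma(z)^3q^{-z(j_1+\dots+j_6+2)}\frac{(q)_{z+1}}{\prod_m(q)_{z-T_m}\prod_k(q)_{Q_k-z}}$$
and $\mu$ is a quadratic polynomial. The term $r^\natural$ is proper on $\mathcal L_1\times\mathbb Z$, where $\mathcal L_1\subset\mathbb Z^6$ is the lattice defined by the parity conditions. Put
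$$\mathcal R(j):=\sum_{\max T_m\le z\le\min Q_k}r^\natural(j,z).$$

Let $\vartheta(j):=i^jq^{j(j+2)/8}$. Turaev's shadow formula for generic $q$ [CM, Section 3] reads
$$(1-q^n)J_n(K;q)=\sum_{j}\Theta(j)\prod_w\mathcal R(j^w),\tag{3.1}$$
$$\Theta(j):=(-1)^nq^{n/2}\prod_R\vartheta(j_R)^{2g_R}\prod_{R\ne R_0}(-1)^{j_R}\{j_R+1\}\prod_{\text{edges}}D\prod_w\bigl(-q^{\mu(j^w)/2}\bigr).$$
Here $w$ runs over the vertices, $j^w$ is the sextuple of colors at $w$, and $j$ runs over the admissible colorings with $j_{R_0}=n-1$. The factorials of individual colors in [CM] cancel between vertices and edges. The powers of $\{1\}$ cancel because $\chi(Y)=1$.

The sum is finite. Hence the cone of admissible real colorings meets $j_{R_0}=0$ only at the origin, and $j_R=O(n)$ for all $R$.

Let $B$ be a set of vertices. Call a closed region *free* if it meets no vertex of $B$, and *frozen* otherwise. Let $\mathcal L_B$ be the lattice of colorings of the regions meeting a vertex outside $B$, subject to the parity conditions at those vertices.

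**Lemma 3.1.** *The term $\Theta_\emptyset:=\Theta$ is proper on $\mathcal L_\emptyset$. For $B\ne\emptyset$, there is a proper term $\Theta_B$ on $\mathcal L_B$ that equals the product of the factors of $\Theta$ involving a free region, up to a monomial independent of the free colors.*

Let $\sigma_m$ be the reflection $j_m\mapsto-j_m-2$ of $\mathcal L_1$. Put $\mathfrak N:=q^{\mu}D_1D_2D_3D_4$. A reflection inverts, up to sign, the two factors $D$ that contain the reflected color.

**Lemma 3.2.** *There is a proper term $P_1=\pm q^{(\mu\circ\sigma_1-\mu)/2}(D_1D_2)^{-1}$ such that, for admissible $j$,*
$$\mathcal R(j)=P_1(j)\sum_{\max(T_3,T_4)\le z\le Q_1}r^\natural(\sigma_1j,z).\tag{3.2}$$
*Exactly two factorials in each summand have negative index, and both are in the denominator.*

By symmetry we obtain terms $P_1,\dots,P_6$. They satisfy
$$P_m^2=\pm\,\mathfrak N\circ\sigma_m/\mathfrak N.\tag{3.3}$$

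## 4. Approximation

Attach to $(j,z)$ the eight angles
$$\alpha_m=\pi h(z-T_m),\qquad\beta_k=\pi h(Q_k-z)\ \ (k\le3),\qquad\beta_4=-\pi hz.$$
Their sum is zero. Put
$$H:=-\frac12\sum_{m,k=1}^4\Lambda(\alpha_m+\beta_k),\qquad F:=\sum_m\Lambda(\alpha_m)+\sum_k\Lambda(\beta_k)+H.$$
Let $\omega(j):=|D_1D_2D_3D_4|^{1/2}$. For tame $X$, (2.3) shows that $\omega=e^{\kappa H}$ and $\omega|r^\natural|=e^{\kappa F}$, up to powers of $N$.

**Lemma 4.1.** *Let eight real angles have sum in $\pi\mathbb Z$, and suppose that $H\le0$. Then $F\le v_8$, with equality only if every angle is $\pi/4$ modulo $\pi$.*

Substitute $hj_m=1+t_m$ and $hz=7/4+s$ in $F$. At $(t,s)=0$ every angle is $\pi/4$ modulo $\pi$, and Taylor expansion gives
$$F(t,s)=v_8-\frac{\pi^2}4\left(\sum t_m^2+\Bigl(4s-\sum t_m\Bigr)^2\right)+\cdots.$$
So the critical value of $F$ in $s$ is a holomorphic function
$$W(t)=v_8-\frac{\pi^2}4\sum t_m^2+\cdots.\tag{4.1}$$

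For $j,\tilde j\in\mathcal L_1$ we use the coordinates
$$\nu=j-d\tilde j\bmod c\mathcal L_1,\qquad t_m=h(j_m+1)-(\tilde j_m+1).$$
Reflecting both $j$ and $\tilde j$ by $\sigma_m$ acts on $\nu$ and changes the sign of $t_m$. We write $|t|$ for the maximum norm.

Put $\mathcal N(t):=\exp\bigl((2iH(t)+\mu^*(t))/\hbar\bigr)$, where $\mu^*$ is the exponent of $q^{\mu/2}$. Put $\Pi_m:=L^2\Phi_{P_m}$. Then $\Pi_m$ equals $\mathcal N\circ\sigma_m/\mathcal N$ times an asymptotic series in $\hbar$ whose leading term has no zeros.

For a product $\sigma=\sigma_m\sigma_k\cdots$ of reflections, let $P_\sigma:=P_m\cdot(P_k\circ\sigma_m)\cdots$, and define $\Pi_\sigma$ in the same way. If the product of the reflections is the identity, then $P_\sigma^4=1$ by (3.3). By Lemma 2.2, $\Pi_\sigma$ is then a power of $L$, and its asymptotic order forces $\Pi_\sigma=1$. So for tame $X$, the $\Pi_\sigma$ form a cocycle on $\{\pm1\}^6$.

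**Proposition 4.2.** *There are absolute constants $\varepsilon,\delta>0$ and functions $A(\nu,t)$, holomorphic for $|t|\le\varepsilon$ and for $X$ in a small sector, with the following properties.*

1. *$W$ is even in each variable, and $\mathcal NA\sim L^{-5/2}e^{\kappa W}(A_0+A_1\hbar+\cdots)$. If $c=1$, then $A_0$ has no zeros.*
2. *For tame $X$, we have $A=\Pi_\sigma\cdot A\circ\sigma$ for every $\sigma$.*
3. *Let $X$ be tame, let $\varepsilon/2\le\rho\le\varepsilon$, and let $j=O(N)$ be admissible. Then*
$$\mathcal R(j;q)=\sum_{\tilde j:\ |t|<\rho}\mathcal R(\tilde j;\tilde q)A(\nu,t)+E(j),\qquad\omega(j)E(j)\preceq e^{\kappa(v_8-\delta)}.$$
*The sum is over admissible $\tilde j$, and has at most one term.*

*Proof.* **Step 1: colors away from the peaks.** Each $\sigma_m$ changes the sign of the contributions of two edges to $H$. Each edge is affected by three of the six reflections. So $\sum_mH(\sigma_mj)=0$, up to $O(h\log N)$, and we may choose $m$ with $H(\sigma_mj)\le O(h\log N)$.

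Estimate the corresponding formula (3.2) term by term. This gives
$$\omega(j)\mathcal R(j)\preceq\exp\bigl(\kappa\max_zF(\sigma_mj,z)\bigr).$$
By Lemma 4.1 and compactness, for each $\rho>0$ this is $\preceq e^{\kappa(v_8-\delta)}$ for some $\delta>0$, unless all eight angles are close to $\pi/4$. In that case the numbers $h(Q_k-T_m)$ are close to half-odd integers. Hence $|t|<\rho$ for some $\tilde j\in\mathcal L_1$. Since $h(Q_k-T_m)$ is close to $\tilde Q_k-\tilde T_m+1/2$, the coloring $\tilde j$ is admissible.

**Step 2: colors near a peak.** The periodic function $F(0,s)=4\Lambda(\pi/4+\pi s)+4\Lambda(\pi/4-\pi s)$ reaches $v_8$ only at integers. Let $|t|\le\varepsilon_1$, with $\varepsilon_1$ a small absolute constant. Up to an error of the allowed size, we may keep only those $z$ for which $s:=hz-\tilde z-7/4$ satisfies $|s|\le1/10$ for some integer $\tilde z$.

In these windows every $l^*$ lies in a compact subset of $(0,1)$. So $z$ is in the range of summation for $j$ exactly when $\tilde z$ is in the range for $\tilde j$, and (2.4) applies to $r^\natural$.

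Fix $\tilde z$ and the residue $\nu_z$ of $z-d\tilde z$. Then $s$ runs through a progression of step $ch$, and $\mathcal N\Phi_{r^\natural}\preceq|e^{\kappa F(t,s)}|$, with $F$ real on the real axis. Use the Abel–Plana formula on a thin rectangle. At height $\pm y$ its kernel gains $e^{-2\pi^2\kappa y}$, while the integrand loses only $e^{O(\kappa y^2)}$. At the two ends, $F$ is below $v_8$ by a fixed amount. Hence the sum may be replaced by an integral.

With
$$\mathcal A(\nu,t):=\frac Lc\sum_{\nu_z\bmod c}\int_{-1/10}^{1/10}\Phi_{r^\natural}\,ds,$$
we obtain, for an absolute $\delta_1>0$,
$$\omega(j)\bigl(\mathcal R(j;q)-\mathcal R(\tilde j;\tilde q)\mathcal A(\nu,t)\bigr)\preceq e^{\kappa(v_8-\delta_1)}.\tag{4.2}$$
The saddle point method gives the expansion in (1) for $\mathcal A$ and small complex $t$. When $c=1$ there is only one $\nu_z$, so the leading term has no zeros.

**Step 3: reflections.** Apply Step 2 to the right side of (3.2). The two negative factorials produce a factor $L^2$. The resulting sum at $\tilde q$ is again (3.2). So (4.2) also holds with $\Pi_m\cdot\mathcal A\circ\sigma_m$ in place of $\mathcal A$.

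Take $\tilde j=0$, for which $|\mathcal R(0;\tilde q)|=|1-\tilde q|\ge1/N$. For each $\nu$, the function
$$g:=\mathcal N\cdot(\mathcal A-\Pi_m\cdot\mathcal A\circ\sigma_m)$$
is then $\preceq e^{\kappa(v_8-\delta_1)}$ on a real grid of spacing $2ch=2/(\pi\kappa)$. On the complex polydisk it is $\preceq e^{\kappa(v_8+C|t|^2)}$.

Interpolate $g$ in each variable at the $\mathfrak n\approx\pi\kappa\varepsilon$ grid points of $[-\varepsilon,\varepsilon]$. On the disk of radius $\varepsilon$, the Lebesgue constant is $\preceq6^{\mathfrak n}$. Estimate the remainder by Cauchy's formula on the circle of radius $10^5\varepsilon$. For $|t|\le\varepsilon$ this gives
$$g\preceq6^{6\mathfrak n}e^{\kappa(v_8-\delta_1)}+6^{5\mathfrak n}\left(\frac2{10^5-1}\right)^{\mathfrak n}e^{\kappa(v_8+C'\varepsilon^2)}.$$
For a small absolute $\varepsilon$, the right side is $\preceq e^{\kappa(v_8-\delta_2)}$ with an absolute $\delta_2>0$. Taking $c=1$ and $t$ near $0$ shows that $W\circ\sigma_m=W$.

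Now define $A:=2^{-6}\sum_\sigma\Pi_\sigma\cdot\mathcal A\circ\sigma$. The cocycle property gives (2). We have $\mathcal N(A-\mathcal A)\preceq e^{\kappa(v_8-\delta_2)}$, so (1) and (3) follow. ∎

Shrinking $\varepsilon$, we may assume from (4.1) that, for $|t|,|t^*|\le\varepsilon$ and $t-t^*=x+iy$,
$$\operatorname{Re}\bigl(W(t)-W(t^*)-dW_{t^*}(t-t^*)\bigr)\le\sum_m(-2x_m^2+3y_m^2).\tag{4.3}$$

## 5. The saddle point

Assign a variable $t_R$ to each region. Put $t_0:=t_{R_0}=hn-p=U/(2\pi i)$, and
$$\psi_R(t):=\frac{\pi^2}{2i}(g_Rt^2+2t),\qquad\mathcal V(t):=\sum_wW(t^w)+\sum_{R\ne R_0}\psi_R(t_R).$$
The exponent of $\vartheta(j)^{2g}$ is $\pi^2g(t^2-1)$, and that of $q^{-(j+1)/2}$ is $2\pi^2t$. Omit the factors $1-q^{j_R+1}$ from $\Theta$. The product of its symbol with $\prod_wA$ then has exponent
$$S(t)=2i\mathcal V(t)+\pi^2g_{R_0}t_0^2-2\pi^2t_0-\pi^2\sum_Rg_R.\tag{5.1}$$

Since $W$ is even, $\partial_mW=-\frac{\pi^2}2t_m(1+O(|t|^2))$. So the critical point equations in the closed variables are
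$$t_R=\frac{-2i}{k_R\bigl(1+O(|t|^2)\bigr)+2ig_R},$$
with absolute implied constants. For large $\ell_0$ and small $t_0$, the right side is a contraction of a small polydisk. Let $S_K(U)$ be the value of $S$ at its fixed point. Let $t^*$ be the fixed point for $t_0=0$. Then
$$|t_R^*|\le\frac4{\ell_R},\qquad0<\lambda_R:=-\operatorname{Im}t_R^*\le\frac{Ck_R}{\ell_R^2}.\tag{5.2}$$

**Proposition 5.1.** *If $\ell_0$ is large, then $K$ is hyperbolic, $S_K(0)\equiv i\operatorname{CV}(K)\pmod{\pi^2}$, and $2S_K'=v+2\pi i$. In particular, $\operatorname{Re}\mathcal V(t^*)=\operatorname{Vol}(K)/2$.*

*Proof.* We use two known facts.

First [CT; see also IK], remove from the exterior of $K$ one circle fiber over each closed region. The result is a hyperbolic manifold $\mathcal M$ made of one block per vertex, and each block consists of two regular ideal octahedra. The cusp of $R$ contains the fiber class and a second curve, whose shear relative to the fiber is the gleam. Filling the second curves for the closed regions recovers the exterior of $K$. For $R_0$, the two curves are the meridian and the longitude of $K$. Let $u_R=2\pi it_R$ and $v_R$ be their logarithmic holonomies.

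Second [WY, Proposition 4.1; PW, Proposition 5.6], the Neumann–Zagier potential of $\mathcal M$ is
$$\mathcal U=2i\sum_wW(t^w)+\pi^2\sum_Rg_R(t_R^2-1).$$
That is, $\partial\mathcal U/\partial u_R=v_R/2$ and $\mathcal U(0)\equiv i\operatorname{CV}(\mathcal M)\pmod{\pi^2}$. The references use the basis with $g_R\in\{0,-\frac12\}$, and a change of basis gives the general case. We fix the orientation of $S^3$ once and for all so that this sign agrees with (3.1). The other convention replaces every knot by its mirror image.

By (5.1),
$$S=\mathcal U-\pi i\sum_{R\ne R_0}u_R+\pi iU.$$
So the critical point equations are the Dehn filling equations $v_R=2\pi i$.

We check that their solution is geometric. Divide each octahedron into four ideal tetrahedra. The holonomy of a block is determined holomorphically by its six $t_R$, because the Gram matrix with off-diagonal entries $-\cos\pi t_m$ is nondegenerate at $t=0$. The ideal vertices are fixed points of the fiber holonomies. So the shapes in a block are holomorphic functions of its six variables, taken from a finite list that is independent of $Y$. They are therefore positively oriented on a polydisk of absolute radius.

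The gluing equations and the formula for $v_R$ hold near $0$, and hence on this whole polydisk. By (5.2), $t^*$ lies in it. Thurston's Dehn filling construction now gives the complete hyperbolic structure on the complement of $K$.

The formula of Neumann–Zagier and Yoshida [NZ, Y] extends over this positively oriented family by [N]. It gives $i\operatorname{CV}(K)\equiv\mathcal U-\pi i\sum u_R=S_K(0)$. Finally, $S_K'=\partial S/\partial U=v/2+\pi i$. ∎

## 6. The Poisson summation formula

In this section $X$ is tame, so $u$ is purely imaginary. Choose $\rho\in[\varepsilon/2,\varepsilon/2+h]$ so that $\pm\rho$ have distance at least a constant times $h$ from the sets $h(\mathbb Z+cmX)$, $|m|\le M$.

Insert Proposition 4.2(3) in (3.1) and expand the product. Let $B$ be the set of vertices at which $E$ is chosen. Fix $B$, the frozen colors, and the dual coloring $\tilde j\in\mathcal L_B$. There are only polynomially many such choices, and all factors evaluated at $\tilde q$ are $\preceq1$.

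By (2.4), what remains is the sum over the free colors, with $|t_R|<\rho$, of
$$\mathcal F:=\Phi_{\Theta_B}\prod_{w\notin B}A(\nu^w,t^w).$$

**The function $\mathcal F$ is invariant under the reflection $\sigma_R$ of each free color.** To see this, let $\sigma_w$ reflect the sheets at $w$ that belong to $R$. The square of $\Theta$ is $\prod_w\mathfrak N(j^w)$ times factors that $\sigma_R$ preserves up to sign. By (3.3), the proper term
$$\frac{\Theta_B\circ\sigma_R}{\Theta_B\prod_{w\notin B}P_{\sigma_w}}$$
has fourth power $1$. Lemma 2.2 and Proposition 4.2(2) give $\mathcal F\circ\sigma_R=L^s\mathcal F$ for an integer $s$. Since $\sigma_R$ is an involution, $\mathcal F\circ\sigma_R=\mathcal F$.

Consider one free region. Put $m:=\tilde j_R+1$, $\nu:=j_R+1-dm$ and $t:=t_R$, and define
$$y:=\mathbf e\left(\frac{\nu-Lt}{2c}\right),\qquad y_m:=\mathbf e(mX/2).$$
The residue $\nu$ modulo $2c$ takes $c$ values. For each of them, the summation points are exactly the solutions of $y=y_m$. The reflection sends $(\nu,t,y)$ to $(-\nu,-t,1/y)$.

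The symbol of $1-q^{j_R+1}$ is $\bigl(1-\mathbf e((a\nu-t)/c)\bigr)/(1-y^2)$. So $f:=(1-y^2)\mathcal F$ is holomorphic in $t$, and $f/y$ is odd under the reflection.

Let $\Gamma_R$ be the polygonal path with vertices $-\rho$, $-\rho-i\lambda_R$, $\rho-i\lambda_R$, $\rho$. Then
$$\sum_{|t|<\rho}\mathcal F=\frac L{2c}\sum_\nu\int_{\Gamma_R}\frac{f\,dt}{(1-yy_m)(1-y/y_m)}.\tag{6.1}$$
To prove this, integrate around the rectangle formed by $\Gamma_R$ and its mirror image. The poles $y=y_m$ contribute $2c/L$ times the left side. The poles $y=1/y_m$ contribute the same amount, by the reflection. Again by the reflection, the two halves of the rectangle give equal integrals.

Formula (6.1) is the Poisson summation formula with opposite Fourier modes combined. The mode belonging to the unfilled cusp, which would otherwise dominate, has cancelled.

Apply (6.1) to all free regions, and let $f$ now denote $\mathcal F\prod_R(1-y_R^2)$. The kernels are bounded on the contours. The two ends of each edge share its factor $D$ equally. So the full integrand is $\preceq e^{\kappa\Xi}$, where
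$$\Xi:=\sum_{w\notin B}\operatorname{Re}W(t^w)+|B|(v_8-\delta)+\sum_{R\text{ free}}\operatorname{Re}\psi_R(t_R).$$

**Proposition 6.1.** *Suppose that $t_0=0$ and $\ell_0$ is large. There is an absolute $\delta'>0$ such that $\Xi\le\operatorname{Re}\mathcal V(t^*)-\delta'$, unless $B=\emptyset$ and every $t_R$ is on the horizontal part of $\Gamma_R$. In that remaining case,*
$$\Xi\le\operatorname{Re}\mathcal V(t^*)-2\sum_Rk_R\bigl(\operatorname{Re}(t_R-t_R^*)\bigr)^2.$$

*Proof.* Apply (4.3) at every $w\notin B$, and collect the contributions to $\Xi-\operatorname{Re}\mathcal V(t^*)$ by region. Write $t_R-t_R^*=x+iy$. All constants $C$ below are absolute.

For a free region, the linear terms cancel because $t^*$ is critical. What remains is at most
$$k_R(-2x^2+3y^2)+\pi^2g_Rxy.$$
On the horizontal part of $\Gamma_R$ we have $y=0$. On a vertical part we have $\rho/2\le|x|\le2\rho$ and $|y|\le\lambda_R$. By (5.2), the contribution there is at most $-k_R(\rho^2/2-C/\ell_0)$.

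For a frozen region, $|y|\le4/\ell_R$. By evenness, $|\partial_mW(t^{*w})|\le C/\ell_R$ for each sheet of $R$. So each passage through a vertex outside $B$ contributes at most
$$\frac{C(|x|+|y|)}{\ell_R}-2x^2+3y^2\le\frac{C}{\ell_R^2}.$$
There are at most $k_R\le\ell_R$ passages, and $|\psi_R(t_R^*)|\le C/\ell_R$. A frozen region therefore contributes at most $C/\ell_0$.

Each vertex of $B$ contributes $v_8-\delta-\operatorname{Re}W(t^{*w})\le-\delta+C/\ell_0$. There are at most $6|B|$ frozen regions. Together, the vertices of $B$ and the frozen regions contribute at most $-|B|(\delta-C/\ell_0)$. Taking $\ell_0$ large proves both statements. ∎

## 7. Proof of Theorem 1.3

Take $B=\emptyset$ and define
$$I_\eta(U,X):=\left(\frac L{2c}\right)^{V+1}\sum_\nu\int f\prod_{R\ne R_0}dt_R,\tag{7.1}$$
where $t_R$ runs over $[-\varepsilon/2,\varepsilon/2]-i\lambda_R$. The sum is over the classes $\nu\in\mathcal L_\emptyset/c\mathcal L_\emptyset$ whose $R_0$-coordinate is
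$$(n-1)-d(p-1)\equiv d-1\pmod c.$$
So (7.1) depends on $N$ and $p$ only through $U$ and $X$. It is holomorphic for small $U$ and for $X$ in a small sector.

Each edge contributes a factor $L$ to $f$, and each vertex a factor $L^{-5/2}$. Hence
$$f\sim L^{-V/2}e^{S(t)/\hbar}(f_0+f_1\hbar+\cdots).$$
For $U=0$ and real $X$, Proposition 6.1 shows that $t^*$ is the unique, nondegenerate maximum of $\operatorname{Re}\mathcal V$ on the contour. The saddle point method with parameters gives (1.1), uniformly for small $U$ and small $\arg X$. The power of $L$ is $(V+1)-V/2-(V+1)/2=1/2$.

If $c=1$, there is a single $\nu$. Then $f_0(t^*)\ne0$, by Proposition 4.2(1) and because $t_R^*\notin\mathbb Z$. So $a_0(0)\ne0$.

Put
$$\mathcal D_N(u):=(1-q^n)J_n(K;q)-(1-\tilde q^{\,p})J_p(K;\tilde q)\,I_\eta(U,X).$$

**Tame $X$.** Replacing $t_0=0$ by $t_0=U/(2\pi i)$ changes $\Xi$ by $O(|u|)$. So for $|u|\le u_0$, with $u_0$ small, Proposition 6.1 lets us discard all terms with $B\ne\emptyset$ and all vertical parts of the contours.

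On the horizontal parts, $|y_R|=e^{-\pi^2\kappa\lambda_R}$. So the kernels in (6.1) may be replaced by $1$, with an exponentially small relative error. The integral is then independent of $\tilde j$. Its coefficient is
$$\sum_{\tilde j}\Theta(\tilde j;\tilde q)\prod_w\mathcal R(\tilde j^w;\tilde q),$$
summed over the admissible colorings with $\tilde j_{R_0}=p-1$. By (3.1), this equals $(1-\tilde q^{\,p})J_p(K;\tilde q)$.

We have $\kappa=\frac N{p\pi}(1+O(|u|))+O(1)$. After shrinking $u_0$, there is therefore $\delta_0>0$ such that, for large $N$,
$$\log|\mathcal D_N(u)|\le N\left(\frac{\operatorname{Vol}(K)}{2p\pi}-3\delta_0\right).\tag{7.2}$$
This holds on the segment $i[-u_0,u_0]$, outside a set $\mathcal E_N$ of measure $O(1/N)$ on which $X$ is not tame.

**Complex $u$.** The polynomial $J_n$ has degree $O(n^2)$, and its coefficients have $\ell^1$-norm $e^{O(n)}$ [GL]. Hence $\mathcal D_N$ is holomorphic on $|u|\le u_0$, and $\log|\mathcal D_N|\le CN$ there.

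Apply the two-constants theorem on the left and right half-disks. On the circle $|u|=2u_1$, the bound (7.2) holds with the extra term
$$C'N\left(\frac{u_1}{u_0}+\omega_N(u)\right),$$
where $\omega_N$ is the harmonic measure of $\mathcal E_N$. The mean of $\omega_N$ over this circle tends to zero.

Choose $u_1$ small. By subharmonicity, (7.2) holds on all of $|u|\le u_1$, with $\delta_0$ in place of $3\delta_0$.

Finally, $q^n=e^{-U/c}$ and $\tilde q^{\,p}=e^{-uX}$. In particular $\mathcal D_N(0)=0$. By the maximum principle, dividing by $1-e^{-U/c}$ preserves the bound up to a constant. This is (1.2), and Proposition 5.1 supplies the remaining assertions. ∎

## 8. Quantum modularity

*Proof of Corollary 1.4.* At $u=0$, the number $J_p(K;\tilde q)$ takes only finitely many values. Whenever it is nonzero, (1.1) and (1.2) give
$$\frac{J_n(K;q)}{J_p(K;\tilde q)}\sim L^{3/2}e^{S_K(0)/\hbar}\sum_{k\ge0}a_k(0)\hbar^k.$$
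This is Conjecture 1.1, with $-iS_K(0)$ as the lift of $\operatorname{CV}(K)$.

Now let $\operatorname{Re}u>0$. Then $e^{-uX}$ and $\tilde q$ tend to zero exponentially. Since $J_p$ is a nonzero Laurent polynomial, $|J_p(K;\tilde q)|\ge e^{-C|u|N}$ for large $N$. Also
$$\operatorname{Re}\bigl(S_K(U)/\hbar\bigr)\ge N\left(\frac{\operatorname{Vol}(K)}{2p\pi}-C|u|\right)-O(1).$$
So for small $u$ the error in (1.2) remains negligible after division by $J_p$. Using $U=u-du/L$, we obtain
$$\frac{J_n(K;q)}{J_p(K;\tilde q)}=\left(\frac{a_0(u)}{1-e^{-u/c}}\exp\left(-\frac{du\,S_K'(u)}{2c\pi i}\right)+O(N^{-1})\right)L^{1/2}e^{S_K(u)/\hbar}.$$
The leading coefficient is independent of $p$. Since $T_K(u)\neq0$ near $0$, this is Conjecture 1.2. ∎

**Remark 8.1.** The sign of $\operatorname{Re}u$ matters. If $\operatorname{Re}u<0$, the factor $1-e^{-uX}$ grows exponentially, and if $u$ is imaginary it oscillates. In those cases Conjecture 1.2 must be corrected by this factor.

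*Proof of Corollary 1.5.* Take a diagram of $K_0$ on the sphere with at least one crossing, and add a kink. Remove the open monogon bounded by the kink. Attach the mapping cylinder of the diagram to the remaining disk. This is Turaev's construction of a shadow [CM, Section 2].

The crossing of the kink becomes an ordinary point of an edge, and the face adjacent to the monogon merges with the boundary annulus. All other faces remain disks. So the shadow is special.

The fibers over its closed regions form an unlink in $S^3=\partial(D^2\times D^2)$. Twisting $m$ times along one of them changes the corresponding gleam by $\pm m$. After sufficiently many twists, every $\ell_R$ is at least $\ell_0$. ∎

As the numbers of twists tend to infinity, the volume tends to $2Vv_8$. So Theorem 1.3 covers hyperbolic knots of arbitrarily large volume.

## 9. Lemmas

*Proof of Lemma 2.1.* Replacing $(\nu,\xi)$ by $(\nu+1,\xi+h)$ permutes the factors of $G$ and increases one argument by $h$. Replacing it by $(\nu-d,\xi-1)$ changes only the factor with $r\equiv\nu-d$, and decreases its argument by $1$. By (2.1),
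$$\frac{G(\nu+1,\xi+h)}{G(\nu,\xi)}=1-\mathbf e\left(\frac{a(\nu+1)-\xi-h}c\right),$$
$$\frac{G(\nu,\xi)}{G(\nu-d,\xi-1)}=1-\mathbf e\left(\frac{\nu-d-(\xi-1)L}c\right).$$
At the given points, these ratios are $1-q^{k+1}$ and $1-\tilde q^{\,\tilde k+1}$. The case $k,\tilde k\ge0$ follows by induction.

For $k,\tilde k<0$, perturb $\xi$ by $x$. The two omitted factors then have ratio $(1-\mathbf e(-x/c))/(1-\mathbf e(-Lx/c))$, which tends to $h$ as $x\to0$.

For the second formula, direct expansion using $ad-bc=1$ gives
$$\eta(X)k(k+1)-X\tilde k(\tilde k+1)=\frac{a\nu(\nu+1-d)}c-\frac{\xi(\xi+h-1)}{ch}+b(2\nu\tilde k+\nu+\tilde k+d\tilde k^2).$$
The sign that depends on $\tilde k$ is $(-1)^{(b+1)(d+1)\tilde k}=1$. Thus
$$\chi(\nu)=(-1)^{(b+1)\nu}\,\mathbf e\left(\frac{a\nu(\nu+1-d)}{2c}\right).$$
It has period $c$, because $(a+1)(c+1)$ is even. ∎

*Proof of Lemma 2.2.* Choose an open cone on which each nonconstant $l_m$ has a fixed sign. Rewrite the negative factorials there using their definition; this preserves properness. Letting $q\to0$ in $Z^4=1$ shows that the new $\Omega$ vanishes. Properness then makes $Z$ constant on the cone.

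By (2.4), $\Phi_Z$ equals a fixed power of $L$ at $(k-d\tilde k,hk-\tilde k)$ for all $k,\tilde k$ deep in the cone. Since $h$ is irrational, these points are dense in $\mathcal L\otimes\mathbb R$ for each residue class. ∎

*Proof of Lemma 3.1.* Since $r^\natural$ is proper, we may test the monomial of a full summand of (3.1) in place of that of $\Theta$.

Raise the color of one sheet by $2$, and call that sheet number $1$. The monomials change as follows.

| factor | multiplier |
|---|---|
| $r(j,z)$ | $q^{j_1+(j_2+\dots+j_6)/2+1-2z}$ |
| $D$ at the edge $123$ | $-q^{(j_2+j_3-j_1)/2}$ |
| $(-1)^j\{j+1\}$ | $q^{-1}$ |
| $\vartheta(j)$ | $-q^{j/2+1}$ |

In each row, the sign is $(-1)^{\Delta}$, where $\Delta$ is the change in the exponent when the same step is repeated. This is the sign rule for properness. Raising any other sheet by $2$ changes these exponents by integers, so the rule persists when a region occurs several times.

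The first exponent is congruent to $j_4/2$ modulo $1$. Hence raising a free color $j_R$ by $2$ changes $\Omega$ by an integer, provided that
$$\sum_{\text{passages of }R}j_4\equiv2g_Rj_R\pmod2.\tag{9.1}$$

To prove (9.1), follow one of the two other sheets along $\partial R$. At each vertex its color changes by $j_4$ modulo $2$. By the definition of the gleam, it returns to itself if $2g_R$ is even, and to the other sheet if $2g_R$ is odd. The colors of the two sheets differ by $j_R$ modulo $2$. This proves (9.1).

Let $\mathcal L'\subset\mathcal L_B$ be generated by the shifts of free colors by $2$. It is a primitive sublattice, because $H_2(Y;\mathbb Z/2)=0$. Choose a complement $\mathcal L''$. Take the product of the factors involving free regions, evaluate it at $k'+k''$, and divide by its monomial at $k''$. The calculation above shows that the result $\Theta_B$ is proper.

For $B=\emptyset$, one more direction remains. The lattice $\mathcal L_\emptyset$ is generated by $\mathcal L'$ and the indicator function $\mathbf 1$ of the unique surface in $Y$ bounded by $K$.

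For fixed $n$, we have shown that $\Omega$ is constant modulo $1$. Since $0\ne J_n\in\mathbb Z[q^{\pm1}]$, it follows that $\Omega$ is integer valued.

At the coloring $k\mathbf 1$, every sum over $z$ has one term. The summand of $J_{k+1}$ is then
$$\bigl((-1)^k\{k+1\}/\{1\}\bigr)^{e}\,\vartheta(k)^{m}$$
for integers $e,m$ independent of $k$. So $\Omega=mk(k+2)/8-ek/2$. Integrality at $k=1$ gives $4\mid m$ and $m/4\equiv e\pmod2$. The sign is therefore $(-1)^{ek}=(-1)^{2\Omega_2}$, as required. ∎

*Proof of Lemma 3.2.* Assume $T_3\ge T_4$, and put $m:=Q_1-T_3$. The sum $\sum_zr(j,z)$ is $r(j,T_3)$ times the balanced series
$${}_4\phi_3\left(\begin{matrix}q^{-m},\ q^{T_3+2},\ q^{T_3-Q_2},\ q^{T_3-Q_3}\\ q^{T_3-T_4+1},\ q^{T_3-T_1+1},\ q^{T_3-T_2+1}\end{matrix};q,q\right),$$
with denominators cleared where necessary.

Apply Sears' transformation [GR, (III.15)], keeping $q^{T_3+2}$ and $q^{T_3-T_4+1}$ fixed. Use $T_1+T_2=Q_1+j_1$ and $Q_2+Q_3=T_3+T_4+j_1$. The result is
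$$\sum_zr(j,z)=\frac{(-1)^{T_1+T_2}}{D_1D_2}\sum_{z=T_3}^{Q_1}\frac{(-1)^z\{z+1\}!\prod_{k=2,3}\{z-Q_k+j_1\}!}{\{Q_1-z\}!\prod_{k=3,4}\{z-T_k\}!\prod_{k=1,2}\{z-T_k+j_1+1\}!}.$$
All indices on the right are nonnegative, by the triangle inequalities. Inverting the two factorials $\{z-Q_k+j_1\}!$ turns the summand into $(-1)^{Q_2+Q_3}r(\sigma_1j,z)$. This gives (3.2).

In Sears' formula, the prefactor and the summands are products of $q$-Pochhammer symbols and integral bilinear powers of $q$. So $P_1(j)\,r^\natural(\sigma_1j,z)/r^\natural(j,T_3)$ is proper, and hence so is $P_1$. ∎

*Proof of Lemma 4.1.* Let $\Sigma:=F-H$ be the sum of the eight values of $\Lambda$. Since $H\le0$, we may assume that $\Sigma\ge v_8=3.6638\ldots$.

The maximum of $\Lambda$ is $\Lambda(\pi/6)=0.5074\ldots$, so each of the eight values exceeds $0.11$. Hence each angle has a representative in $(0.025,\pi/2)$, where $\Lambda$ is strictly concave. The sum of these representatives is $\pi$, $2\pi$ or $3\pi$.

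By Jensen's inequality, the sum $3\pi$ is impossible, and the sum $2\pi$ forces every angle to be $\pi/4$.

Suppose that the sum is $\pi$. Then $\Sigma\le8\Lambda(\pi/8)<3.93$. If two angles had sum at least $\pi/2$, concavity would give
$$\Sigma\le2\Lambda(\pi/4)+6\Lambda(\pi/12)<3.51,$$
which is a contradiction. So every $\Lambda(\alpha_m+\beta_k)$ is positive.

Divide the sixteen pairs $(m,k)$ into four perfect matchings. In each matching, the four sums $\alpha_m+\beta_k$ add up to $\pi$. The smallest of them lies in $(0.05,\pi/4]$, where $\Lambda>0.16$. Therefore $H<-0.32$, and $F<3.61<v_8$. ∎
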